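\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\calclayout
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\ram}{\operatorname{ram}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
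\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}

\title[Ozaki's theorem for two primes at once]
{Maximal Unramified $2$- and $3$-Extensions with Prescribed Galois
Groups:\\ Ozaki's Theorem for Two Primes at Once}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R29, 11R32; Secondary 11R37, 11R45, 11N36}
\keywords{class field tower, ideal class group problem, unramified
extension, embedding problem, cubic field, Selberg sieve}

\begin{document}

\begin{abstract}
By theorems of Yahagi and Ozaki, the $p$-class group of a number field,
and even its $p$-class tower group, can be prescribed for one prime $p$
at a time.  We show that the primes $2$ and $3$ can be prescribed
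together.  For every finite $2$-group $G_2$ and every finite $3$-group
$G_3$, there are infinitely many totally real fields whose $2$-class
tower group is $G_2$ and whose $3$-class tower group is $G_3$.  In
particular, every abelian group of order $2^a3^b$ is the
$\{2,3\}$-part of a class group.  We bound the degree of the fields
explicitly.  For the pair $(\Z/2\Z)^m$, $(\Z/3\Z)^m$ the bound has
order $m^2$, which is optimal.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

It is an old open problem whether every finite abelian group is the
class group of a number field.  Every such group is a subgroup of a
class group, by Cornell \cite{Cornell}, and is the class group of a
ring of $S$-integers, by Perret \cite{Perret}.  For the class group
itself, the known general results determine a single Sylow subgroup.
Gerth realized every elementary abelian $p$-group as a $p$-class group
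\cite{Gerth}, and Yahagi realized every finite abelian $p$-group
\cite{Yahagi}.

Write $L_p(F)$ for the maximal pro-$p$ extension of $F$ that is
unramified at all places, finite and infinite.  Ozaki showed that
$\Gal(L_p(F)/F)$ can be any finite $p$-group \cite{Ozaki}.  Hajir,
Maire and Ramakrishna gave an effective proof, valid over any base
field of class number prime to $p$ \cite{HMR}, and Maire and Sankara
treated towers with splitting conditions \cite{MS}.  For odd $p$, Kim
lowered the degree of $F$ by realizing a whole Frattini layer of the
group in a single step \cite{Kim}.

All these constructions pass through a chain of $p$-extensions chosen
by Chebotarev's theorem.  At a prime $\ell\neq p$, the class group of
such an extension is expected to vary randomly, and the constructions
give no control of it.  Nor can one take the compositum of a field
made for $p$ with a field made for $\ell$, since both Sylow subgroups
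may then grow.  To our knowledge, it was not known for any pair of
primes that the two Sylow subgroups of the class group can be chosen
independently.  In this article we prove this for the pair $\{2,3\}$,
and we prove it for the two class field towers.

For a finite $p$-group $G$, let
\[
 P_0(G)=G,\qquad P_{i+1}(G)=P_i(G)^p\,[P_i(G),G],
\]
and let $c(G)$ be the least $i$ with $P_i(G)=1$.

\begin{theorem}\label{thm:main}
Let $G_2$ be a group of order dividing $2^m$ and $G_3$ a group of order
dividing $3^m$.  Let $k_0$ be a totally real field with class number
prime to $6$, for instance $\Q$.  There are infinitely many totally
real fields $F\supset k_0$ such that
\[
 \Gal(L_2(F)/F)\simeq G_2,
 \qquad
 \Gal(L_3(F)/F)\simeq G_3,
\]
and
\begin{equation}\label{eq:main-bound}
 [F:k_0]\leq 6(m+3)^2\,2^{c(G_2)}\,3^{c(G_3)}.
\end{equation}
\end{theorem}

For abelian groups, class field theory turns this into a statement
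about class groups.

\begin{corollary}\label{cor:class-group}
Let $A$ be an abelian group of order $2^a3^b$.  There are infinitely
many totally real fields $F$ with $\Cl(F)\simeq A\times A'$, where
$A'$ has order prime to $6$.
\end{corollary}

When $c(G_2)$ and $c(G_3)$ are bounded, \eqref{eq:main-bound} is
quadratic in $m$, and Theorem~\ref{thm:elementary} shows that this
order is best possible.  For one odd prime alone, Kim's bound has the
Frattini length in place of $c(G)$, and the Frattini length may be
smaller.

We keep Ozaki's plan of solving an embedding problem with ramification
and then absorbing the ramification by a base change.  As in
\cite{Kim}, one base change handles a whole layer of the group.  The
new point is that the ramified solution can be made so rigid that the
base change is left almost free.  We then choose the base change by
counting, so that the class group does not grow at the other prime.
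At $3$ we use non-Galois cubic extensions and the mean value theorems
of Datskovsky--Wright \cite{DW} and Bhargava--Shankar--Wang
\cite{BSW}, which extend \cite{DH,Bhargava} to number fields.  The use
of such mean values with local conditions to prove indivisibility goes
back to Nakagawa and Horie \cite{NH}.  At $2$ we use quadratic
extensions with one varying ramified prime, and we sieve binary cubic
forms.  Over $\Q$ this idea is due to Belabas and Fouvry \cite{BF}.

Section~\ref{sec:preliminaries} collects some standard facts.
Sections~\ref{sec:inertia} and~\ref{sec:absorb} contain the algebra,
and Sections~\ref{sec:cubic} and~\ref{sec:quadratic} contain the
counting.  The theorem is proved in Section~\ref{sec:proof}, and the
degree is discussed in Section~\ref{sec:elementary}.

\section{Some preliminary results}\label{sec:preliminaries}

In what follows, $k$ is a totally real field of degree $n$, with
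absolute Galois group $\cG_k$.  A prime is a finite place.  We write
$I_v\subset\cG_k$ for an inertia group at a place $v$; at a real place
this is the decomposition group.  For a finite $\cG_k$-module $M$ and
a finite set $R$ of primes, put
\[
 H^1_R(k,M)=\{x\in H^1(k,M): x|_{I_v}=0
 \text{ for every place }v\notin R\}.
\]
For a finite extension $F/k$, we denote the relative discriminant by
$\fd_{F/k}$, the kernel of the norm $\Cl(F)\to\Cl(k)$ by $\Cl(F/k)$,
and the order of that kernel by $h(F/k)$.

\subsection{Finite $p$-groups}

Put $h^i(Q)=\dim H^i(Q,\F_p)$.  If $|Q|=p^q$, then
\begin{equation}\label{eq:h-bounds}
 h^1(Q)\leq q,\qquad h^2(Q)\leq\binom{q+1}2;
\end{equation}
see \cite[Lemma~2.1]{Kim}.  If $K\subsetneq K'$ are Galois pro-$p$
extensions of $k$, then $K'$ contains an extension of $K$ of degree
$p$ that is Galois over $k$.  We use this without further comment.

\begin{lemma}\label{lem:two-lines}
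Let a finite $p$-group $Q$ act linearly on $W\simeq\F_p^2$, and let
$Y\subset W$ be a stable line.  Suppose that $Q$ is generated by
elements each of which stabilizes some line other than $Y$.  Then $Q$
acts trivially on $W$.
\end{lemma}

\begin{proof}
An element of $p$-power order acts trivially on any line that it
stabilizes, and two distinct lines span $W$.
\end{proof}

\subsection{Base change of degree prime to $\ell$}

Let $F/k$ have degree prime to the prime $\ell$.  The permutation
module then splits as $\F_\ell[\cG_k/\cG_F]=\F_\ell\oplus M$.  By
Mackey's formula, Shapiro's isomorphism matches unramified classes
with unramified classes.  Thus
\begin{equation}\label{eq:shapiro}
 \Hom(\Cl(F),\F_\ell)\simeq
 \Hom(\Cl(k),\F_\ell)\oplus H^1_\emptyset(k,M).
\end{equation}
The $\ell$-part of $\Cl(F)$ is the direct sum of those of $\Cl(k)$ and
$\Cl(F/k)$, so
\begin{equation}\label{eq:relative}
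 \ell\nmid h(F/k)\iff H^1_\emptyset(k,M)=0.
\end{equation}

\begin{lemma}\label{lem:stability}
Suppose that $L_\ell(k)/k$ is finite and that $\ell$ divides neither
$[F:k]$ nor $h(F/k)$.  Then
$\Gal(L_\ell(F)/F)\simeq\Gal(L_\ell(k)/k)$.
\end{lemma}

\begin{proof}
Put $K=L_\ell(k)$ and $Q=\Gal(K/k)$.  The degrees of $F$ and $K$ over
$k$ are coprime.  Hence $\cG_K$ is transitive on $\cG_k/\cG_F$, and
$M^{\cG_K}=0$.  Inflation--restriction gives
$H^1(k,M)\simeq H^1(K,M)^Q$.  Since $K/k$ is unramified, it follows
that
\[
 H^1_\emptyset(K,M)^Q\simeq H^1_\emptyset(k,M)=0.
\]
As $Q$ is an $\ell$-group, $H^1_\emptyset(K,M)=0$.  We have
$\ell\nmid h(K)$, so \eqref{eq:shapiro} for $FK/K$ gives
$\ell\nmid h(FK)$.  Therefore $L_\ell(F)=FK$.
\end{proof}

\subsection{Characters with prescribed ramification}

Fix a prime number $p$.  Call a prime $v$ of $k$
\emph{$p$-admissible} if $\Nm v\equiv1\pmod p$.  Put
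$U_v=\cO_v^\times$ for finite $v$ and $U_v=k_v^\times$ for real $v$.
If $v$ is $p$-admissible, then $\Hom(U_v,\F_p)$ is a line.  For a
finite set $S$ of $p$-admissible primes, put
\begin{align*}
 V_S&=\{a\in k^\times: a\in U_vk_v^{\times p}\text{ for all }v,\
 a\in k_v^{\times p}\text{ for }v\in S\}/k^{\times p},\\
 D_S&=\bigoplus_{v\notin S}\Hom(U_v,\F_p).
\end{align*}
Each prime of $S$ imposes at most one linear condition on the global
units, so
\begin{equation}\label{eq:dim-V}
 \dim V_S\geq n-1-|S|.
\end{equation}
Every $a\in V_S$ has a class in
$U_vk_v^{\times p}/k_v^{\times p}=U_v/U_v^p$.  Define a map to the
dual space by
\[
 \Lambda:D_S\longrightarrow V_S^\vee,\qquad
 \Lambda\bigl((\phi_v)_v\bigr)(a)=\sum_v\phi_v(a).
\]
By local class field theory, a character of $\cG_k$ gives a character
of each $U_v$.  This defines $\ram:H^1(k,\F_p)\to D_S$.  The next lemma
is a form of the criterion of Gras and Munnier \cite{GM}.

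\begin{lemma}\label{lem:GM}
The image of $\ram:H^1(k,\F_p)\to D_S$ is the kernel of $\Lambda$.
\end{lemma}

\begin{proof}
Let $J_k$ be the id\`ele group.  By the definition of $V_S$, the
sequence of compact groups
\[
 V_S\longrightarrow\prod_{v\notin S}U_v/U_v^p
 \longrightarrow J_k/k^\times J_k^p
\]
is exact.  Take Pontryagin duals and apply class field theory.
\end{proof}

\section{Extensions with small inertia groups}\label{sec:inertia}

In this section $p$ is any prime number.  For a finite set $S$ of
$p$-admissible primes, let $L_S$ be the compositum of all finite Galois
$p$-extensions of $k$ that are unramified outside $S$ and have
ramification index at most $p$ at each prime of $S$.  Tame inertia is
procyclic, so the same bound on the ramification indices holds in
$L_S$.  Note that $L_\emptyset=L_p(k)$.

We call $S$ \emph{$p$-rigid} if $L_S/k$ is finite and its Galois group
is generated by Frobenius elements at those primes of $S$ that are
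unramified in $L_S$.  Generation can be tested modulo the Frattini
subgroup, so the choice of Frobenius elements is irrelevant.

\subsection{One central step}

\begin{proposition}\label{prop:step}
Suppose that $Q=\Gal(L_S/k)$ is finite.  Put $d=h^1(Q)$, and assume
\begin{equation}\label{eq:step-rank}
 n\geq|S|+h^2(Q)+2d+1.
\end{equation}
There is a set $T$ of $d$ $p$-admissible primes outside $S$ with the
following properties.
\begin{enumerate}
\item We have $L_{S\cup T}=L_S$, and Frobenius elements at the primes
of $T$ generate $Q$.  In particular, $S\cup T$ is $p$-rigid.
\item Let $\Gamma\to Q$ be a surjection with kernel $Z$ of order $p$.
Suppose that the inverse image of each inertia subgroup of $Q$ is
central in $\Gamma$ and has exponent $p$.  Then there are a
$p$-admissible prime $v_0\notin S\cup T$ and an isomorphism
\[
 \Gal(L_{S\cup T\cup\{v_0\}}/k)\simeq\Gamma
\]
compatible with the maps to $Q$.
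\end{enumerate}
\end{proposition}

\begin{proof}
Put $K=L_S$.  Every $\xi\in H^1(K,\F_p)^Q$ cuts out a field $K_\xi$
that is Galois over $k$.  Let $\cE$ be the set of those $\xi$ for which
$K_\xi/k$ has ramification index at most $p$ at each prime of $S$.
This is a subspace, and it contains the restrictions of all elements of
$H^1(k,\F_p)$.

For $v\notin S$ we have $I_v\subset\cG_K$.  The character $\xi|_{I_v}$
is invariant under the decomposition group.  It therefore extends to
that group, whose quotient by $I_v$ is $\widehat\Z$ or trivial, and so
it defines a character of $U_v$.  We obtain a linear map
\[
 \ram:\cE\longrightarrow D_S
\]
compatible with the map of Lemma~\ref{lem:GM}.  It is injective by the
maximality of $K$.  Put
\[
 \cB=\Lambda(\ram\cE)\subset V_S^\vee.
\]
By the five-term sequence, the image of $H^1(k,\F_p)$ has codimension
at most $h^2(Q)$ in $\cE$.  Lemma~\ref{lem:GM} thus gives
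$\dim\cB\leq h^2(Q)$.

We now choose $T$.  Put $k'=k(\mu_p)$ and identify $\mu_p$ with $\F_p$.
Let $\overline Q\simeq\F_p^d$ be the Frattini quotient of $Q$.
Restriction to $K$ and the Kummer pairing give a homomorphism
\[
 \cG_{k'}\longrightarrow\overline Q\times V_S^\vee.
\]
Let $\Pi$ be its image.  Since $p\nmid[k':k]$, the group $\Pi$ maps onto
both factors.  Given $(g,\lambda)\in\Pi$, Chebotarev's theorem provides
infinitely many primes of $k'$ of degree one over $k$ with Frobenius
$(g,\lambda)$.  Apart from finitely many exceptions, the prime $v$ of
$k$ below such a prime is $p$-admissible and has Frobenius $g$ in
$\overline Q$, and the power residue symbol is a generator $\theta_v$
of $\Hom(U_v,\F_p)$ with $\Lambda(\theta_v)=\lambda$.

By \eqref{eq:dim-V} and \eqref{eq:step-rank}, each fibre of
$\Pi\to\overline Q$ is an affine subspace of $V_S^\vee$ of dimension at
least $\dim V_S-d\geq h^2(Q)+d$.  Let $g_1,\dots,g_d$ be a basis of
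$\overline Q$.  We can therefore choose $(g_i,\lambda_i)\in\Pi$, one
after another, so that $\lambda_1,\dots,\lambda_d$ are linearly
independent modulo $\cB$.  Let $T=\{v_1,\dots,v_d\}$ be a corresponding
set of primes.

If $L_{S\cup T}\neq K$, there is a nonzero $\xi\in\cE$ with
$\ram\xi=\sum_{i\geq1}t_i\theta_{v_i}$.  Then
$\sum t_i\lambda_i\in\cB$, so every $t_i$ is zero.  This contradicts
the injectivity of $\ram$ and proves (1).

For (2), we first lift $\cG_k\to Q$ locally.  At $v\notin S$ the map is
unramified, so it lifts.  At $v\in S$, the maximal pro-$p$ quotient of
the local Galois group is
$\langle\sigma,\tau\mid\sigma\tau\sigma^{-1}=\tau^{\Nm v}\rangle$.  Any
lifts to $\Gamma$ of the images of $\sigma$ and $\tau$ satisfy this
relation, because the second lift is central and killed by $p$.  The
map
\[
 H^2(k,\F_p)\longrightarrow\prod_vH^2(k_v,\F_p)
\]
is injective, by restriction to $k'$ and the Brauer--Hasse--Noether
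theorem.  Hence there is a global lift $\rho:\cG_k\to\Gamma$.

Identify $Z$ with $\F_p$ and put $\xi_0=\rho|_{\cG_K}$.  For $v\in S$
the group $\rho(I_v)$ is cyclic and killed by $p$, so $\xi_0\in\cE$.
Put
\[
 \lambda_0=\Lambda(\ram\xi_0)-\lambda_1-\dots-\lambda_d,
\]
and choose a new prime $v_0$ as above with
$\Lambda(\theta_{v_0})=\lambda_0$.  By Lemma~\ref{lem:GM}, after
twisting $\rho$ by a character $\cG_k\to Z$ we may assume that
\[
 \ram\xi_0=\theta_{v_0}+\theta_{v_1}+\dots+\theta_{v_d}.
\]
Then $\rho(I_{v_i})=Z$ for $0\leq i\leq d$, so $\rho$ is surjective.
The field $L$ that it cuts out lies in $L_{S'}$, where
$S'=S\cup T\cup\{v_0\}$.

It remains to prove that $L=L_{S'}$.  Since
$\lambda_0+\dots+\lambda_d\in\cB$, a combination
$\sum_{i\geq0}t_i\lambda_i$ lies in $\cB$ only if all the $t_i$ are
equal.  Hence
\begin{equation}\label{eq:one-line}
 \dim\{\xi\in\cE:\ram\xi\text{ is supported on }T\cup\{v_0\}\}\leq1.
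\end{equation}
Suppose that $\widetilde L\subset L_{S'}$ has degree $p$ over $L$ and
is Galois over $k$.  Put $W=\Gal(\widetilde L/K)$ and
$Y=\Gal(\widetilde L/L)$.  For $0\leq i\leq d$, an inertia group at
$v_i$ is a subgroup of $W$ of order $p$.  It differs from $Y$, because
$v_i$ ramifies in $L$.  Thus $W\simeq\F_p^2$.  A Frobenius element
normalizes the corresponding inertia group, and the Frobenius elements
at $T$ generate $Q$.  By Lemma~\ref{lem:two-lines}, $Q$ acts trivially
on $W$.  The two-dimensional space $\Hom(W,\F_p)$ is then contained in
the space in \eqref{eq:one-line}, a contradiction.
\end{proof}

\subsection{A central layer}

\begin{proposition}\label{prop:layer}
Suppose that $Q=\Gal(L_p(k)/k)$ is finite, and let
\[
 1\longrightarrow A\longrightarrow\Gamma\longrightarrow Q
 \longrightarrow1
\]
be a central extension by an elementary abelian $p$-group.  Assume that
$|\Gamma|\leq p^m$ and $n\geq m^2+3m+1$.  Then there is a $p$-rigid set
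$S$ with
\[
 \Gal(L_S/k)\simeq\Gamma,\qquad |S|\leq\tfrac12(m^2+3m).
\]
\end{proposition}

\begin{proof}
Choose $A=A_0\supset A_1\supset\dots\supset A_a=1$ with quotients of
order $p$.  Starting from $S_0=\emptyset$, we use
Proposition~\ref{prop:step}(2) to construct sets $S_j$ with
$\Gal(L_{S_j}/k)\simeq\Gamma/A_j$, compatibly with the maps to $Q$.
Since $L_p(k)/k$ is unramified, the inertia subgroups of $\Gamma/A_j$
lie in $A/A_j$.  Their inverse images in $\Gamma/A_{j+1}$ are therefore
central of exponent $p$.

The step from a group of order $p^q$ adds at most $q+1$ primes, so
$|S_j|\leq\binom{m+1}2$ throughout.  By \eqref{eq:h-bounds}, the right
side of \eqref{eq:step-rank} never exceeds
$2\binom{m+1}2+2m+1=m^2+3m+1$.  Finally,
Proposition~\ref{prop:step}(1) makes $S_a$ rigid by adding at most $m$
primes.
\end{proof}

\section{Absorbing the ramification}\label{sec:absorb}

We next give conditions under which a base change $F/k$ turns $L_S$
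into the full $p$-class field tower of $F$.  The conditions involve the
set $S$, but not the field $L_S$.  This is what will allow us to find
$F$ by counting.

\subsection{Quadratic base change}

\begin{proposition}\label{prop:absorb2}
Let $S$ be $2$-rigid.  Let $F/k$ be a quadratic extension whose set of
ramified places is $S\cup\{\fq\}$, where $\fq\notin S$ is a prime of
odd norm.  Then $\Gal(L_2(F)/F)\simeq\Gal(L_S/k)$.
\end{proposition}

\begin{proof}
Put $L=L_S$, $\Gamma=\Gal(L/k)$ and $M=FL$.  The prime $\fq$ ramifies
in $F$ and not in $L$, so $\Gal(M/F)\simeq\Gamma$.  By Abhyankar's
lemma, $M/F$ is unramified.

Suppose that $M\neq L_2(F)$.  Since $L_2(F)/k$ is a Galois pro-$2$
extension, there is an unramified quadratic extension $\widetilde M/M$
that is Galois over $k$.  Put $W=\Gal(\widetilde M/L)$ and
$Y=\Gal(\widetilde M/M)$.  If $v\in S\cup\{\fq\}$ is unramified in $L$,
then an inertia group at $v$ is a subgroup of $W$ of order $2$ other
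than $Y$.  Hence $W\simeq\F_2^2$.  By rigidity and
Lemma~\ref{lem:two-lines}, $\Gamma$ acts trivially on $W$.

The inertia group at $\fq$ is therefore normal in
$\Gal(\widetilde M/k)$.  Its fixed field is quadratic over $L$, Galois
over $k$ and unramified outside $S$, with ramification indices at most
$2$.  This contradicts the definition of $L_S$.
\end{proof}

\subsection{Cubic base change}\label{ss:cubic}

Let $\chi$ be a nontrivial quadratic character of $\cG_k$, and let
$k_\chi$ be the field it cuts out.  Since
$S_3=\F_3\rtimes\{\pm1\}$, the homomorphisms $\cG_k\to S_3$ with sign
$\chi$ are the cocycles with values in $\F_3(\chi)$.  A subgroup of
$\cG_k$ fixes one of the three points exactly when the cocycle
restricts to a coboundary on it.  Consequently, the pairs $\pm\phi$ of
nonzero classes in $H^1(k,\F_3(\chi))$ correspond to the isomorphism
classes of cubic extensions $F/k$ with quadratic resolvent $k_\chi$.
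Moreover, $\phi|_{I_v}\neq0$ if and only if $v$ is totally ramified in
$F$.

Let $S$ be a finite set of $3$-admissible primes.  Let $F/k$ be a
totally real non-Galois cubic extension with resolvent $k_\chi$, and
let $R$ be its set of totally ramified primes.  We say that $F$ is
\emph{adapted to $S$} if
\begin{enumerate}
\item $R\supsetneq S$, and $\Nm v\equiv2\pmod3$ for all
$v\in R\setminus S$;
\item $\dim H^1_R(k,\F_3(\chi))=1$.
\end{enumerate}
No condition is placed on the partially ramified primes.

\begin{proposition}\label{prop:absorb3}
If $S$ is $3$-rigid and $F$ is adapted to $S$, then
$\Gal(L_3(F)/F)\simeq\Gal(L_S/k)$.
\end{proposition}

\begin{proof}
Put $L=L_S$, $\Gamma=\Gal(L/k)$ and $M=LFk_\chi$.  No nontrivial
quotient of $S_3$ is a $3$-group, so $\Gal(M/k)=\Gamma\times S_3$.  The
ramification index of $M/k$ is $3$ at the primes of $R$, where inertia
is tame and hence cyclic.  It is at most $2$ at all other places.  In
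particular, $FL/F$ is unramified with group $\Gamma$.  Since
$[M:FL]=2$, it suffices to show that $3\nmid h(M)$.

Suppose otherwise, and take a simple quotient $Y$ of the
$\Gamma\times S_3$-module $\Cl(M)/3\Cl(M)$.  The normal $3$-subgroup
$\Gamma\times A_3$ acts trivially on it, so $Y\simeq\F_3$ or
$Y\simeq\F_3(\chi)$.  Let $\widetilde M/M$ be the corresponding
unramified cubic extension.  It is Galois over $k$.

The group $W=\Gal(\widetilde M/Lk_\chi)$ has order $9$.  If $v\in R$ is
unramified in $L$, then an inertia group at $v$ is a subgroup of $W$ of
order $3$ other than $Y$.  Such $v$ exist because $R\neq S$, so
$W\simeq\F_3^2$.  The group $\Gal(Lk_\chi/k)=\Gamma\times C_2$ acts on
$W$.  The inertia line at $v$ is stable under a Frobenius element
$(g_v,\epsilon_v)$, and hence under $(g_v,1)$, which is one of its
powers.  By rigidity and Lemma~\ref{lem:two-lines}, $\Gamma$ acts
trivially on $W$.  Maschke's theorem for $C_2$ now gives
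\[
 W=Y\oplus W',\qquad W'\simeq\F_3(\chi),
\]
with $W'$ normal in $\Gal(\widetilde M/k)$.

Suppose first that $Y\simeq\F_3(\chi)$.  All the groups
$H^i(\Gamma\times C_2,\F_3(\chi))$ vanish, so
\[
 H^1\bigl(\Gal(\widetilde M/k),\F_3(\chi)\bigr)
 \simeq\Hom_{\Gamma\times C_2}(W,\F_3(\chi))\simeq\F_3^2.
\]
Outside $R$, the inertia groups of $\widetilde M/k$ have order at most
$2$.  This space therefore inflates injectively into
$H^1_R(k,\F_3(\chi))$, contrary to condition (2).

Suppose next that $Y\simeq\F_3$.  Then $\Gal(\widetilde M/k)/W'$ is a
central extension of $\Gamma\times C_2$ by $Y$.  The inverse image of
$C_2$ is normal and cyclic of order $6$, so its subgroup of order $2$
is normal.  Dividing by that subgroup gives a Galois $3$-extension
$\widetilde L/k$ with $[\widetilde L:L]=3$.  It is unramified outside
$R$, and its ramification indices are at most $3$.  A prime with
$\Nm v\equiv2\pmod3$ cannot ramify in a Galois $3$-extension.  Hence
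$\widetilde L\subset L_S=L$, which is absurd.
\end{proof}

\section{Cubic extensions with odd relative class number}
\label{sec:cubic}

\begin{proposition}\label{prop:cubic}
Let $S$ be a set of $s$ $3$-admissible primes of $k$.  Suppose that
$s=0$ or that $n\geq3s+15$.  Then there are infinitely many cubic
extensions $F/k$ adapted to $S$ with $h(F/k)$ odd.
\end{proposition}

Condition (2) of \S\ref{ss:cubic} says that $F$ has no companion with
the same resolvent.  To estimate directly how often it fails, one would
have to count pairs of cubic fields.  We avoid this by combining first
moments with global duality.

\subsection{Mean values}

We recall the results that we need from \cite{BSW}.  Let
$e\in\{2,3\}$.  For each place $v$ of $k$, let $\Sigma_v$ be a set of
\'etale $k_v$-algebras of degree $e$.  The collection $\Sigma$ is
\emph{acceptable} if, for almost all $v$, the set $\Sigma_v$ contains
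all unramified algebras and all algebras of splitting type $(1^2)$ or
$(1^21)$, according to the degree.  Put
\[
 m_v(\Sigma)=\Bigl(1-\frac1{\Nm v}\Bigr)
 \sum_{E\in\Sigma_v}\frac{|\fd_{E/k_v}|_v}{|\Aut E|}
 \quad(v\nmid\infty),\qquad
 m_v(\Sigma)=\sum_{E\in\Sigma_v}\frac1{|\Aut E|}
 \quad(v\mid\infty).
\]
Let $r_k$ be the residue of $\zeta_k$ at $1$.

\begin{theorem}[{\cite[Theorems~2 and~6(b)]{BSW}}]\label{thm:BSW}
Let $\Sigma$ be acceptable.  Consider the isomorphism classes of
extensions $F/k$ of degree $e$, with Galois closure of group $S_e$,
such that $F\otimes k_v\in\Sigma_v$ for all $v$ and
$\Nm\fd_{F/k}\leq X$.  Let $X\to\infty$.
\begin{enumerate}
\item Their number, counted with weights $|\Aut(F/k)|^{-1}$, is
\[
 \Bigl(\frac{r_k}2\prod_vm_v(\Sigma)+o(1)\Bigr)X.
\]
\item If $e=3$ and $\Sigma_v=\{\R^3\}$ at the $n$ real places of $k$,
then the average of $|\Cl(F/k)[2]|$ tends to $1+4^{-n}$.
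\end{enumerate}
\end{theorem}

Since $\mu_3\not\subset k$, there are infinitely many primes with
$\Nm v\equiv2\pmod3$.  Let $T$ be a set of $t$ such primes.  Let $\cX$
be the set of quadratic characters $\chi\neq1$ such that the real
places and the primes of $S$ split in $k_\chi$, and the primes of $T$
are inert.  Order $\cX$ by $\Nm\fd_{k_\chi/k}$.  For a nonnegative
function $u$ on $\cX$, let $\E u$ be the upper limit of its averages.

For $R\subset S\cup T$, let $N_R(\chi)$ be the number of cubic
extensions $F/k$ with resolvent $k_\chi$ whose set of totally ramified
primes is exactly $R$.  All these extensions are totally real.  Let
$N'_R(\chi)$ be the number of them with $h(F/k)$ even.

\begin{lemma}\label{lem:means}
For every $R\subset S\cup T$,
\[
 \E N_R=2^{|R|-1}3^{-n},\qquad
 \E N'_R\leq2^{|R|-1}12^{-n}.
\]
\end{lemma}

\begin{proof}
The fields $k_\chi$, and the cubic fields counted by $N_R$, are both
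defined by acceptable collections.  We compare the local masses.

At a real place, the ratio of the cubic mass to the quadratic mass is
$\frac16/\frac12=\frac13$.  Let $v\notin R$ be a prime.  A cubic
algebra that is not totally ramified is either $k_v\times E$, with
resolvent $E$, or the unramified cubic field, with split resolvent.  In
both cases it has the same discriminant as its resolvent.  If $E$ is a
field, then $|\Aut(k_v\times E)|=2$.  If $E$ is split, the two cubic
algebras contribute $\frac16+\frac13=\frac12$.  So the ratio is $1$.

Let $v\in R$.  If $v\in S$, there are three totally ramified cubic
extensions of $k_v$, and they are cyclic.  If $v\in T$, there is one,
it has no nontrivial automorphism, and its resolvent is the unramified
quadratic field.  In both cases the resolvent is the prescribed one and
the discriminant has valuation $2$.  The ratio is $2(\Nm v)^{-2}$.

This discussion also shows that
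$\fd_{F/k}=\fd_{k_\chi/k}\prod_{v\in R}v^2$.  Apply
Theorem~\ref{thm:BSW}(1) to the quadratic fields with bound $X$ and to
the cubic fields with bound $X\prod_{v\in R}(\Nm v)^2$.  The quadratic
fields carry the weight $\frac12$, and the first formula follows.  By
Theorem~\ref{thm:BSW}(2), the upper density of the cubic fields with
$h(F/k)$ even is at most $4^{-n}$.  This gives the second.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cubic}}

For $\chi\in\cX$, put $M=\F_3(\chi)$ and $H=H^1_{S\cup T}(k,M)$.  If
$v\in S\cup T$, then Frobenius acts on $M$ as multiplication by
$\Nm v$.  Hence $H^1(k_v,M)/H^1_{\rm ur}(k_v,M)$ is a line.  Choosing
bases $e_v$ of these lines, we get a map
\begin{equation}\label{eq:code}
 H\longrightarrow\bigoplus_{v\in S\cup T}\F_3e_v,
\end{equation}
which is injective when $N_\emptyset(\chi)=0$.

Let $M^*=\Hom(M,\mu_3)$, let $H_v\subset H^1(k_v,M)$ be the local
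conditions that define $H$, and let $H^*$ be the dual Selmer group.
The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} reads
\[
 \frac{|H|}{|H^*|}=\frac{|H^0(k,M)|}{|H^0(k,M^*)|}
 \prod_v\frac{|H_v|}{|H^0(k_v,M)|}.
\]
Both global $H^0$ vanish, since $\chi$ is nontrivial and totally even.
The local factor is $3$ on $S\cup T$, is $\frac13$ at the real places,
and is $1$ elsewhere.  Therefore
\begin{equation}\label{eq:GW}
 \dim H\geq s+t-n.
\end{equation}

\emph{The case $s=0$.}  Take $t=n+1$.  By Lemma~\ref{lem:means},
\[
 \E\Bigl(N_\emptyset+\sum_{R\subset T}N'_R\Bigr)
 \leq\frac{3^{-n}}2+\frac{3^{n+1}12^{-n}}2\leq\frac16+\frac38<1.
\]
So the sum in parentheses vanishes for infinitely many $\chi$.  For
such a $\chi$, \eqref{eq:GW} gives $H\neq0$.  Choose a nonzero
$\phi\in H$ whose support $R$ in \eqref{eq:code} is minimal.  Then
$R\neq\emptyset$, and minimality forces $H^1_R(k,M)=\F_3\phi$.  The
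field attached to $\phi$ is adapted to $\emptyset$.  Its relative class
number is odd because $N'_R(\chi)=0$.

\emph{The case $s\geq1$.}  Take $t=3^{n+1}$.  With $\{v,w\}$ running
over the two-element subsets of $T$, put
\[
 u_1=\sum_{R\subset S}N_R,\qquad
 u_2=\sum_{\{v,w\}}N'_{S\cup\{v,w\}},\qquad
 u_3=\sum_{\{v,w\}}N_{\{v,w\}}.
\]
Lemma~\ref{lem:means} and $n\geq3s+15$ give
\begin{align*}
 \E u_1&\leq\tfrac12\,3^{s-n}<\tfrac18,\\
 \E u_2&\leq t^2\,2^s\,12^{-n}=9\cdot2^s(3/4)^n
 \leq9\,(3/4)^{15}<\tfrac18,\\
 \E u_3&\leq t^2\,3^{-n}=3t.
\end{align*}
By Markov's inequality, infinitely many $\chi\in\cX$ satisfy
\[
 u_1=u_2=0,\qquad u_3\leq4t.
\]
Fix one of them.  Let $P$ be the cokernel of \eqref{eq:code}, and let
$f_v\in P$ be the image of $e_v$.  By \eqref{eq:GW}, $|P|\leq3^n$.  For
$R\subset S\cup T$, the map \eqref{eq:code} identifies $H^1_R(k,M)$
with the space of linear relations among the $f_v$, $v\in R$.  Since
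$u_1=0$, the $f_v$ with $v\in S$ are independent.  Let $P_S$ be their
span and let $\sigma\neq0$ be their sum.

If $f_v=\pm f_w$ for distinct $v,w\in T$, then $N_{\{v,w\}}\geq1$.
Hence at most $t+2u_3\leq9t$ ordered pairs $(v,w)\in T^2$ satisfy
$f_v=\pm f_w$.  By the Cauchy--Schwarz inequality, the $f_v$ with
$v\in T$ take at least $t/9=3^{n-1}$ values up to sign.  So the set
$C=\{\pm f_v:v\in T\}$ has at least $2\cdot3^{n-1}-1$ elements, and
\[
 |C\cap(-\sigma-C)|\geq2|C|-3^n\geq3^{n-1}-2>3^s=|P_S|.
\]
There are therefore $v,w\in T$ and signs such that
\begin{equation}\label{eq:relation}
 \sigma\pm f_v\pm f_w=0,\qquad f_v\notin P_S.
\end{equation}
Here $v\neq w$, since otherwise $\sigma=0$ or $f_v=\pm\sigma$.

Put $R=S\cup\{v,w\}$.  The vectors indexed by $S\cup\{v\}$ are
independent.  Thus $H^1_R(k,M)$ is the line spanned by the relation
\eqref{eq:relation}, whose support is all of $R$.  The corresponding
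cubic field is adapted to $S$, and its relative class number is odd
because $u_2=0$.

In both cases, distinct characters $\chi$ give distinct fields.\qed

\section{Quadratic extensions with relative class number prime to
\texorpdfstring{$3$}{3}}\label{sec:quadratic}

Fix a finite set $S$ of primes of odd norm, and let $\fs$ be their
product.  In this section the implied constants and the terms $o(1)$
may depend on $k$ and $S$.

\begin{proposition}\label{prop:quadratic}
Suppose that $n\geq4$.  There are infinitely many quadratic extensions
$F/k$ with $3\nmid h(F/k)$ whose set of ramified places is
$S\cup\{\fq\}$ for some prime $\fq\notin S$ of odd norm.
\end{proposition}

These extensions have density zero, so Theorem~\ref{thm:BSW} does not
apply to them.  We use an upper bound sieve instead.  It loses a factor
linear in $n$, while the real places gain a factor $3^n$.

\subsection{Cubic fields with almost prime discriminant}

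\begin{lemma}\label{lem:sieve}
Let $C(X)$ be the number of isomorphism classes of totally real cubic
extensions $E/k$ with $\fd_{E/k}=\fs\fq$, where $\fq$ is a prime with
$X<\Nm\fq\leq2X$.  Then
\[
 C(X)\leq(15n+o(1))\,6^{-n}\frac X{\log X}.
\]
\end{lemma}

\begin{proof}
We average a lattice point count over $\GL_2(\A)/\GL_2(k)$, in the
manner of \cite{DW,Bhargava}.  Here $\A=k_\infty\times\A_\fin$ is the
ad\`ele ring of $k$, and $\cO=\cO_k$.

\emph{Step 1: set-up.}  Let $\cV$ be the space of binary cubic forms
$f=ax^3+bx^2y+cxy^2+dy^3$, with discriminant $\Delta$ and with the
action
\[
 (gf)(x,y)=\det(g)^{-1}f((x,y)g)
\]
of $\GL_2$.  Then $\Delta(gf)=\det(g)^2\Delta(f)$, and $g$ acts on
$\cV$ with determinant $\det(g)^2$.  Over a field or a local ring, the
orbits correspond to the cubic algebras.  The correspondence preserves
discriminants and identifies stabilizers with automorphism groups
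\cite[\S2]{GL}.  Over a field, the irreducible forms correspond to the
cubic field extensions.

Give $\GL_2(\cO_v)$ volume $1$ at each prime, and use the measure
$|\det g|^{-2}\prod dg_{ij}$ at each real place.  Let $D_k$ be the
discriminant of $k$, and put
\[
 \nu(g)=|\det g|_\A^{-2},\qquad\kappa=D_k^2\,r_k\,\zeta_k(2).
\]
Our measure $dg$ is $\kappa$ times the Tamagawa measure, and $\GL_2$
has Tamagawa number $1$; see \cite{Weil} or \cite[\S2.3]{BSW}.
Therefore
\begin{equation}\label{eq:tamagawa}
 \nu\text{ maps the measure $dg$ on }\GL_2(\A)/\GL_2(k)
 \text{ to }\frac\kappa2\,\frac{d\nu}\nu.
\end{equation}

Fix a compact box $B\subset\cV(k_\infty)=\R^{4n}$ of positive volume on
which the $n$ discriminants are positive and their product lies in
$[1,2]$.  Take $X$ large, and put
\[
 z=X^{1/(10n)},\qquad Y=X\Nm\fs.
\]
Let $\Psi$ be the characteristic function of the set of
$f\in B\times\cV(\widehat\cO)$ such that
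\[
 v(\Delta(f))=1\quad(v\in S),\qquad
 v(\Delta(f))=0\quad(v\notin S,\ \Nm v<z).
\]
Define
\[
 \Theta(g)=\sum_{\substack{f\in\cV(k)\\ f\text{ irreducible}}}\Psi(gf),
 \qquad
 \mathcal I=\int_{Y/2\leq\nu(g)\leq2Y}\Theta(g)\,dg,
\]
the integral being taken in $\GL_2(\A)/\GL_2(k)$.

\emph{Step 2: a lower bound for $\mathcal I$.}  Let $E$ be counted by
$C(X)$, and let $f_E\in\cV(k)$ be a corresponding form.  The ideal
$\fd_{E/k}$ is not a square, so $E/k$ is not Galois and $f_E$ has
trivial stabilizer.  After unfolding, the orbit of $f_E$ contributes to
$\mathcal I$ the measure of
\begin{equation}\label{eq:unfolded}
 \{g\in\GL_2(\A):\Psi(gf_E)=1,\ Y/2\leq\nu(g)\leq2Y\}.
\end{equation}
Choose $g_E\in\GL_2(\A_\fin)$ such that $g_Ef_E$ corresponds at every
prime $v$ to $\cO_E\otimes_\cO\cO_v$.  Suppose that
$g_\fin\in\GL_2(\widehat\cO)g_E$ and $g_\infty f_E\in B$.  Then
$\Psi(gf_E)=1$, and the product formula gives
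\[
 \nu(g)=\Nm\fd_{E/k}\,/\,|\Delta(g_\infty f_E)|_\infty\in[Y/2,2Y].
\]
So $g$ lies in \eqref{eq:unfolded}.

At a real place, $g\mapsto gf_E$ is a six-to-one map onto the forms of
positive discriminant.  It pulls the invariant measure
$df/|\Delta(f)|$ back to $dg$.  By invariance, it is enough to check
this at $g=1$ for the form $x^2y+xy^2$, which has discriminant $1$.
There the derivative sends the four elementary matrices to $x^2y$,
$xy^2$, $x^3+2x^2y$ and $2xy^2+y^3$, so its determinant is $\pm1$.
Hence \eqref{eq:unfolded} has measure at least $6^n\vol(B)/2$, and
\begin{equation}\label{eq:I-lower}
 \mathcal I\geq\tfrac12\,6^n\vol(B)\,C(X).
\end{equation}

\emph{Step 3: the cusp.}  By reduction theory \cite{Godement}, there is
a compact set $\Omega\subset\GL_2(\A)$ such that every coset has a
representative
\[
 g=\omega\cdot\lambda^{-1}\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},
 \qquad\omega\in\Omega,\quad\lambda>0,\quad t\geq1.
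\]
The real numbers $\lambda$ and $t$ are embedded diagonally in
$k_\infty$.  In our region of integration,
$\lambda^{4n}\asymp\nu(g)\asymp X$.  The Haar measure of a Siegel set
carries the factor $t^{-2n}\,dt/t$.  Hence, outside a part of the
region of measure $O((\log X)^{-2n})$, we may take $t\leq\log X$.

If $\Psi(gf)=1$, then $f$ lies in a fixed lattice in $\cV(k)$, and the
conjugates of $a,b,c,d$ are
\[
 O(\lambda t^{-3}),\qquad O(\lambda t^{-1}),\qquad
 O(\lambda t),\qquad O(\lambda t^3),
\]
respectively.  An irreducible form has $a\neq0$, which forces
$\lambda t^{-3}\gg1$.  Thus $\Theta(g)\ll\lambda^{4n}\ll X$ for every
$t$.  The exceptional part of the region therefore contributes
$o(X/\log X)$ to $\mathcal I$.

\emph{Step 4: the sieve.}  Suppose that $t\leq\log X$.  The lattice
\[
 \cL=\{g_\infty f: f\in\cV(k),\ g_\fin f\in\cV(\widehat\cO)\}
 \subset\R^{4n}
\]
has covolume $D_k^2/\nu(g)$.  It contains $4n$ independent vectors of
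length $O(\eta)$, where $\eta=X^{-1/(4n)}(\log X)^3$.  For an ideal
$\fm$, the map $g_\infty f\mapsto g_\fin f$ identifies $\cL/\fm\cL$
with $\cV(\cO/\fm)$.  Since $\fm\cL\supset(\Nm\fm)\cL$, the lattice
$\fm\cL$ has a fundamental domain of diameter $O(\eta\Nm\fm)$.  If
$\eta\Nm\fm\leq1$, each coset of $\fm\cL$ therefore has
\begin{equation}\label{eq:coset}
 \frac{\nu(g)\vol(B)}{D_k^2\,(\Nm\fm)^4}\bigl(1+O(\eta\Nm\fm)\bigr)
\end{equation}
points in $B$.

Let $v$ be a prime of norm $q$.  There are $(q-1)(q^3-q)$ forms over
$\F_q$ with nonzero discriminant, so the condition $v(\Delta)=0$ has
density
\[
 \delta_v=(1-q^{-1})(1-q^{-2}).
\]
Suppose that $q$ is odd.  If $v(\Delta)=1$, then the reduction has one
double and one simple root.  There are $q^3-q$ such reductions, and
each is a smooth point of $\Delta=0$.  So the condition $v(\Delta)=1$
has density $q^{-4}(q^3-q)(1-q^{-1})=\delta_v/q$.

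Put
\[
 M_g=\frac{\nu(g)\vol(B)}{D_k^2\Nm\fs}\prod_{v\in S}\delta_v.
\]
Let $\fe$ run over the squarefree ideals prime to $\fs$, and let
$w(\fe)$ be the number of prime factors of $\fe$.  For $\Nm\fe<z^2$,
apply \eqref{eq:coset} with $\fm=\fs^2\fe$.  The number of points of
$\cL\cap B$ for which $g_\fin f$ satisfies the conditions at $S$ and
has discriminant divisible by $\fe$ is
\[
 M_g\prod_{v\mid\fe}(1-\delta_v)+\varrho_\fe,
 \qquad\varrho_\fe\ll2^{w(\fe)}\eta X.
\]
Here we used $1-\delta_v\leq2/\Nm v$.  Selberg's sieve
\cite[Theorem~7.1]{FI}, whose proof applies unchanged to ideals, gives
\[
 \Theta(g)\leq\frac{M_g}J+\sum_{\Nm\fe<z^2}3^{w(\fe)}|\varrho_\fe|,
 \qquad
 J=\sum_{\Nm\fe<z}\ \prod_{v\mid\fe}\frac{1-\delta_v}{\delta_v}.
\]
The remainder is $O(\eta Xz^{2+\varepsilon})$ for every
$\varepsilon>0$.  This saves a power of $X$, because
$\frac1{5n}<\frac1{4n}$.

The Dirichlet series attached to the summands of $J$ is $\zeta_k(s+1)$
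times an Euler product that converges absolutely near $s=0$.  At $s=0$
its factor at $v$ is $(1-q^{-1})/\delta_v=(1-q^{-2})^{-1}$ for
$v\notin S$, and $1-q^{-1}=\delta_v(1-q^{-2})^{-1}$ for $v\in S$.
Therefore
\[
 J\sim r_k\,\zeta_k(2)\Bigl(\prod_{v\in S}\delta_v\Bigr)\log z.
\]
We conclude that, uniformly for $t\leq\log X$,
\[
 \Theta(g)\leq(1+o(1))\frac{\nu(g)\vol(B)}{\kappa\,\Nm\fs\,\log z}.
\]
By \eqref{eq:tamagawa}, the integral of $\nu$ over our region is
$\frac34\kappa Y$.  Together with Step~3, this gives
\[
 \mathcal I\leq\Bigl(\frac{15n}2+o(1)\Bigr)\vol(B)\frac X{\log X}.
\]
Now compare with \eqref{eq:I-lower}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:quadratic}}

Take $p=2$, and let $d$ be the $2$-rank of $\Cl(k)$.  The exact
sequence
\[
 1\longrightarrow\cO_k^\times/\cO_k^{\times2}\longrightarrow
 V_\emptyset\longrightarrow\Cl(k)[2]\longrightarrow1
\]
gives $\dim V_\emptyset=n+d$.  For a prime $v$ of odd norm, let
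$\theta_v$ be the nontrivial quadratic character of $U_v$.  Apply
Lemma~\ref{lem:GM} to the empty set.  A quadratic character ramified
exactly at $S\cup\{\fq\}$ exists if and only if
\[
 \Lambda(\theta_\fq)=\sum_{v\in S}\Lambda(\theta_v)
 \quad\text{in }V_\emptyset^\vee,
\]
and in that case there are $2^d$ such characters.  This condition
prescribes the Frobenius of $\fq$ in $k(\sqrt{V_\emptyset})/k$, which
has degree $2^{n+d}$.  By Chebotarev's theorem, the number of the
resulting fields $F$ with $X<\Nm\fq\leq2X$ is
\[
 (1+o(1))\,2^{-n}\frac X{\log X}.
\]

Suppose that $F=k_\chi$ is one of them and that $3\mid h(F/k)$.  By
\eqref{eq:relative}, $H^1_\emptyset(k,\F_3(\chi))\neq0$.  So $F$ is the
resolvent of a cubic extension $E/k$ in which no prime is totally
ramified.  The field $E$ is totally real.  As in the proof of
Lemma~\ref{lem:means}, $\fd_{E/k}=\fd_{F/k}=\fs\fq$.  Since $E$
determines $F$, Lemma~\ref{lem:sieve} bounds the proportion of such $F$
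by $15n\,3^{-n}+o(1)$.  For $n\geq4$ we have $15n\,3^{-n}<1$.\qed

\section{Proof of the main theorem}\label{sec:proof}

The results above allow us to add a layer to one tower while leaving
the other unchanged.

\begin{proposition}\label{prop:main-step}
Let $\{p,\ell\}=\{2,3\}$, and suppose that $L_p(k)$ and $L_\ell(k)$ are
finite over $k$.  Let $\Gamma$ be a central extension of
$\Gal(L_p(k)/k)$ by an elementary abelian $p$-group.  Assume that
$|\Gamma|\leq p^m$ and $n\geq2(m+3)^2$.  Then there is a totally real
extension $F/k$ of degree $p$ with
\[
 \Gal(L_p(F)/F)\simeq\Gamma,\qquad
 \Gal(L_\ell(F)/F)\simeq\Gal(L_\ell(k)/k).
\]
\end{proposition}

\begin{proof}
Proposition~\ref{prop:layer} gives a $p$-rigid set $S$ with
$\Gal(L_S/k)\simeq\Gamma$ and
\[
 3|S|+15\leq\tfrac32(m^2+3m)+15\leq2(m+3)^2\leq n.
\]
If $p=2$, choose $F$ by Proposition~\ref{prop:quadratic} and apply
Proposition~\ref{prop:absorb2}.  If $p=3$, choose $F$ by
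Proposition~\ref{prop:cubic} and apply Proposition~\ref{prop:absorb3}.
In either case $F$ is totally real, its $p$-class tower group is
$\Gamma$, and $\ell\nmid h(F/k)$.  Lemma~\ref{lem:stability} gives the
assertion at $\ell$.
\end{proof}

To begin the induction, we need a field of large degree in which both
towers are trivial.

\begin{lemma}\label{lem:start}
If $h(k)$ is prime to $6$, then $k$ has infinitely many totally real
cubic extensions with class number prime to $6$.
\end{lemma}

\begin{proof}
Since $L_3(k)=k$, the empty set is $3$-rigid.  Let $F$ be any of the
fields given by Proposition~\ref{prop:cubic} with $s=0$.  Then
$L_3(F)=F$ by Proposition~\ref{prop:absorb3}, and $L_2(F)=F$ by
Lemma~\ref{lem:stability}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r\geq1$ be the integer with
\[
 2(m+3)^2\leq3^r<6(m+3)^2.
\]
Applying Lemma~\ref{lem:start} $r$ times, we obtain a totally real
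field $k_1$ of degree $3^r$ over $k_0$ with class number prime to $6$.

For $0\leq i<c(G_2)$, the group $G_2/P_{i+1}(G_2)$ is a central
extension of $G_2/P_i(G_2)$ by an elementary abelian $2$-group.  Apply
Proposition~\ref{prop:main-step} to these extensions in turn.  After
$c(G_2)$ quadratic steps we reach a totally real field whose $2$-class
tower group is $G_2$ and whose $3$-class tower is trivial.  Now treat
$G_3$ in the same way.  This takes $c(G_3)$ cubic steps, none of which
changes the $2$-class tower group.  The final field $F$ has the
required towers, and
\[
 [F:k_0]=3^r\,2^{c(G_2)}\,3^{c(G_3)}.
\]
This proves \eqref{eq:main-bound}.  There are infinitely many choices
for the first cubic extension of $k_0$, and each $F$ has finitely many
subfields.  So there are infinitely many $F$.
\end{proof}

\begin{remark}
The theorem determines the two towers separately.  It does not
determine the maximal unramified pro-$\{2,3\}$ extension of $F$, which
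may be larger than their compositum.  It also says nothing about primes
$\ell\geq5$.  Section~\ref{sec:inertia} is valid for every $p$, but
Sections~\ref{sec:cubic} and~\ref{sec:quadratic} depend on the
enumeration of cubic and quartic fields.
\end{remark}

\section{Application: elementary abelian groups}\label{sec:elementary}

Let $\tau(G_2,G_3)$ be the least degree of a number field whose $2$- and
$3$-class tower groups are $G_2$ and $G_3$.  For a single odd prime
$p$, Kim proved that the least degree needed for $(\Z/p\Z)^m$ has order
$m^2$ \cite[Theorem~7.1]{Kim}.  Prescribing the two towers together
costs only a constant factor.

\begin{theorem}\label{thm:elementary}
For every $m\geq1$,
\[
 \binom m2\leq
 \tau\bigl((\Z/2\Z)^m,(\Z/3\Z)^m\bigr)\leq36(m+3)^2.
\]
\end{theorem}

\begin{proof}
Both groups have $c=1$, so the upper bound is \eqref{eq:main-bound}
with $k_0=\Q$.  The lower bound already holds at the prime $3$, as in
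\cite{Kim}.  If $G=\Gal(L_3(F)/F)$, then Shafarevich's inequality
\cite{Shafarevich} gives
\[
 h^2(G)-h^1(G)\leq\dim\cO_F^\times/\cO_F^{\times3}\leq[F:\Q].
\]
For $G=(\Z/3\Z)^m$ the left side equals $\binom m2$.
\end{proof}

\end{document}
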